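\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,tikz}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\one}{\mathbf 1}

\title{Ground state of the $O(1)$ loop model with open boundaries
and totally symmetric alternating sign matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We find and prove a Razumov--Stroganov correspondence for the dense $O(1)$
loop model on a strip with two distinct open boundaries. We consider the strip
of width $N$ on which the two tiles are equally likely and every line reaching
a side ends there. The probability of each of its $2^N$ extended link patterns
is proportional to a weighted number of totally symmetric alternating sign
matrices of order $4N+3$, and also of order $4N+5$. The weights are positive
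and explicit. The proof is elementary and rests on a local conservation law
for fully packed loops.
\end{abstract}

\section{Introduction}

Razumov and Stroganov \cite{RS1}, following \cite{BGN}, discovered that two
different lattice models produce the same random link pattern. One is the
dense $O(1)$ loop model, or critical bond percolation, on a half-infinite
cylinder. The other is the Fully Packed Loop (FPL) model on a finite square,
whose configurations are alternating sign matrices (ASM). Cantini and
Sportiello proved this correspondence \cite{CS1,CS2} by means of Wieland's
gyration \cite{Wie}. Analogous statements were conjectured for the strip with
closed and with mixed boundary conditions, where vertically symmetric, and
vertically and horizontally symmetric, ASMs appear \cite{RS2,PRGN,MNGB,dG}.

The strip with two open boundaries has not fitted into this picture. De Gier
and Rittenberg \cite{dGR} proposed an FPL description of the quotient in which
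the two boundaries are identified. For the full model, which remembers on which
side each line ends, Cantini \cite{Can} and de Gier, Ponsaing and Shigechi
\cite{dGPS} studied the ground state by the qKZ method of \cite{DFZJ}. They
obtained a product of four symplectic characters for the sum of its components.
The authors of \cite{dGPS} point out that even this sum had no combinatorial
interpretation, and we know of no conjecture for the individual components.

In this work we give such an interpretation, component by component. The
objects to be counted are the \emph{totally symmetric} ASMs (TSASM). Their
fundamental domain is a triangle. One side carries the points of the link
pattern, and the other two, which lie on a median and on a diagonal of the
matrix, play the roles of the two boundaries. The result,
Theorem~\ref{main}, concerns the fully open strip, on which each line that
reaches a side is absorbed. In the Hamiltonian of \cite{Can} this is the point
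$\alpha_L=\alpha_R=3/2$. We do not obtain a correspondence for other values of
the boundary couplings.

TSASMs have appeared before in a related setting. Hagendorf and Li\'enardy
\cite{HL} connected their number to the sum of the spin components of an
eigenvector of the XXZ chain with diagonal boundary fields. That is a different
vector, and link patterns play no role there.

The main obstacle is that gyration does not preserve the reflection symmetries
of an ASM. We use instead a telescoping argument, of the kind introduced by
Sutherland \cite{Sut}, which carries the Hamiltonian through the FPL lattice
one row at a time. We found the operator that does this from the $sl_4$
structure of the FPL model with lines of two colours \cite{DCN,JZJ}. A
two-colour extension of the correspondence is also the subject of work of
Cantini and Sportiello \cite{Spo}. The weight on the diagonal was suggested by
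a reflection matrix of Gandenberger \cite{Gan}. None of these works is needed
in the proofs.

In Section~\ref{strip} we define the loop model and characterize its ground
state. In Section~\ref{asm} we associate a link pattern to a TSASM and state
the correspondence. Section~\ref{local} contains the local relations, in the
bulk, on the left side and on the diagonal. In Section~\ref{ground} we combine
them, treat the third side and conclude. There we also obtain a companion
result for diagonally symmetric ASMs. One computation is placed in
Appendix~\ref{app}.

\section{The two boundaries Temperley--Lieb algebra and the open strip}
\label{strip}

\subsection{Diagrams and extended link patterns}

We work with finite sets of \emph{legs}, each of which is empty ($0$) or
occupied ($1$). The name of a leg also denotes its occupation number. A
\emph{diagram} is a partial matching of the occupied legs in which every
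unmatched occupied leg is attached to one of two labels, $L$ or $R$.

We write $[xy]$ for an arc joining $x$ and $y$. \emph{Occupied legs that are
not displayed in a product of arcs are attached to $R$}. In particular the
empty product $\one$ is the diagram with all its occupied legs attached to $R$.

Diagrams are glued along legs. The result is zero if the occupations do not
agree. Otherwise one follows the lines, and erases closed loops and lines with
both ends on labels. Gluing is associative and is extended by linearity.

An \emph{extended link pattern} is a diagram on occupied points $1,\dots,N$
that can be drawn without crossings in a half-plane, with $L$ before point $1$
and $R$ after point $N$. As in \cite{Can}, we encode it by a word with a letter
$c$ for each point connected to its left and a letter $o$ for each point
connected to its right. There are $2^N$ such patterns.

The two boundaries Temperley--Lieb algebra, with all loop weights equal to $1$,
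acts on their span. The generator $e_j$ joins the lines that ended at $j$ and
$j+1$, and creates a new arc between these points. The generator $f_L$ attaches
to $L$ both point $1$ and the line that ended there. The generator $f_R$ does
the same with point $N$ and $R$. Denoting the identity by $I$, we set
\begin{equation}\label{ham}
H=\sum_{j=1}^{N-1}(e_j-I)+\tfrac32(f_L-I)+\tfrac32(f_R-I).
\end{equation}

\subsection{Transfer matrix and ground state}

Take a strip of width $N$ that extends upwards to infinity, and fill each face
independently with one of two tiles, each with probability $1/2$. The tile
$\alpha$ joins the left side of the face to the bottom, and the top to the
right side. The tile $\beta$ joins the left side to the top, and the bottom to
the right side. Lines reaching the sides of the strip are attached to $L$ and
$R$. Let $\mathbb P_N(\pi)$ be the probability that the $N$ points at the
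bottom are connected according to $\pi$.

\begin{proposition}\label{kernel}
The kernel of $H$ is spanned by $\sum_\pi\mathbb P_N(\pi)\,\pi$.
\end{proposition}

\begin{proof}
Put $\tau=(\alpha+\beta)/2$ and $\tau'=(\alpha-\beta)/2$, and let juxtaposition
of tiles mean horizontal concatenation. The transfer matrix $\mathcal T$ is a
row of $N$ tiles $\tau$ with its ends attached to $L$ and $R$. Let
$\mathcal T_j$ be the same row with $\tau'$ in position $j$.

Gluing $e_j$ below $\tau\tau$ gives $(3\beta\alpha+\zeta)/4$, and gluing it
above gives $(3\alpha\beta+\zeta)/4$. Here $\zeta$ consists of an arc on top,
an arc at the bottom and a horizontal line. Hence
\[
[e_j,\mathcal T]=\tfrac32(\mathcal T_{j+1}-\mathcal T_j).
\]
On the first tile we have $f_L\circ\alpha=\alpha$, $\beta\circ f_L=\beta$ and
$f_L\circ\beta=\alpha\circ f_L$, so $[f_L,\mathcal T]=\mathcal T_1$. Likewise
$[f_R,\mathcal T]=-\mathcal T_N$. It follows that $[H,\mathcal T]=0$.

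The product $e_1e_3\cdots$, followed by $f_R$ if $N$ is odd, sends every
pattern to $ococ\cdots$. So does the row $\beta\alpha\beta\alpha\cdots$.
Therefore the Markov generator $H$ and the stochastic matrix $\mathcal T$ each
have a unique stationary vector up to scale, and the two vectors agree since
the operators commute. The row $\beta\alpha\beta\alpha\cdots$ occurs almost
surely in the strip, so $\mathbb P_N$ is well defined. It is stationary for
$\mathcal T$.
\end{proof}

\section{Totally symmetric alternating sign matrices}\label{asm}

\subsection{Fully packed loops on a triangle}

An ASM is a square matrix whose rows and columns have sum $1$ and have all
their partial sums in $\{0,1\}$. It is totally symmetric if it is invariant
under the eight symmetries of the square. We spell out the usual translation of
such a matrix into a lattice configuration, in the manner of \cite{Kup}.

Let $A$ be a TSASM of order $2n+3$. Its central row and column are
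$(1,-1,\dots,1)$, and its first row and column vanish away from the centre. It
is therefore determined by the symmetric array $a_{ij}=A_{i+1,j+1}$,
$1\le i,j\le n$. Put
\[
\rho_{ij}=\sum_{j'\le j}a_{ij'},\qquad \kappa_{ij}=\sum_{i'\le i}a_{i'j}.
\]
A symmetric array comes from a TSASM exactly when all these sums lie in
$\{0,1\}$ and $\kappa_{nj}\equiv j\pmod 2$.

Consider the grid with vertices $(i,j)$, $1\le j\le i\le n$, where $i$ numbers
the rows from the top. Off-diagonal vertices have four edges. A diagonal vertex
has only a left and a bottom edge. There are $n$ external edges on the left and
$n$ at the bottom. Declare the edge between $(i,j)$ and $(i,j+1)$ occupied if
$\rho_{ij}+n+i+j$ is odd, and the edge below $(i,j)$ occupied if
$\kappa_{ij}+n+i+j$ is even.

At an off-diagonal vertex, the equality
$\rho_{ij}-\rho_{i,j-1}=\kappa_{ij}-\kappa_{i-1,j}$ says that exactly two edges
are occupied. At a diagonal vertex we have $a_{ii}=\kappa_{ii}-\rho_{i,i-1}$,
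with no constraint. We thus obtain a bijection between TSASMs and sets of
occupied edges such that
\begin{itemize}
\item every off-diagonal vertex has degree two;
\item all the bottom edges are occupied;
\item the left edge of row $i$ is occupied if and only if $n-i$ is odd.
\end{itemize}
An off-diagonal entry is non-zero when the line goes straight through its
vertex. A diagonal entry is non-zero when its vertex has degree one.

There are $N=\lfloor n/2\rfloor$ occupied left edges, which we number from the
bottom to the top. Attach the bottom edges to $L$, and the diagonal vertices of
degree one to $R$. This defines an extended link pattern $\pi(A)$; see
Figure~\ref{fig}.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=0.8]
\foreach \i in {1,...,4}{
  \draw[gray,dotted] (0.3,-\i)--(\i,-\i)--(\i,-4.7);
  \foreach \j in {1,...,\i}{\fill (\j,-\i) circle (2pt);}}
\draw[very thick] (0.3,-1)--(1,-1);
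\draw[very thick] (0.3,-3)--(1,-3)--(1,-2)--(2,-2)--(2,-3)--(3,-3)--(3,-4.7);
\draw[very thick] (1,-4.7)--(1,-4)--(2,-4)--(2,-4.7);
\draw[very thick] (4,-4)--(4,-4.7);
\node at (0,-1) {$2$}; \node at (0,-3) {$1$};
\node at (3.3,-1.9) {$R$}; \node at (2.5,-5.2) {$L$};
\end{tikzpicture}
\caption{A TSASM of order $11$. The non-zero entries in the triangle are
$a_{11}=a_{43}=1$ and $a_{44}=-1$. The link pattern is $co$ and the weight
is $2$.}\label{fig}
\end{figure}

\subsection{The correspondence}

Let $\mu(A)$ be the number of non-zero entries among $a_{11},\dots,a_{nn}$. Let
$\nu(A)$ be the number of zeros among $a_{n1},\dots,a_{n,n-1}$, which lie next
to the central row. Define
\[
w(A)=3^{\lfloor\mu(A)/2\rfloor}\,(2/3)^{\lfloor\nu(A)/2\rfloor},
\qquad
\psi_n(\pi)=\sum_{A:\ \pi(A)=\pi}w(A),
\]
where $A$ runs over the TSASMs of order $2n+3$.

\begin{theorem}\label{main}
Let $n\ge2$ and $N=\lfloor n/2\rfloor$. For every extended link pattern $\pi$
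on $N$ points,
\[
\mathbb P_N(\pi)=\frac{\psi_n(\pi)}{\sum_{\pi'}\psi_n(\pi')}.
\]
\end{theorem}

For example, the thirteen TSASMs of order $11$ are distributed as follows.
\[
\begin{array}{c|cccc}
\pi & cc & co & oc & oo\\ \hline
\text{weights} & 3,1 & 3,3,2,2,2 & 2,2,2,\frac23 & 2,2\\[2pt]
\mathbb P_2(\pi) & 3/20 & 9/20 & 5/20 & 3/20
\end{array}
\]

The strip is symmetric under reflection, while the triangle has no symmetry
exchanging $L$ and $R$. We therefore obtain an analogue for TSASMs of the
hidden dihedral symmetry found by Wieland \cite{Wie}.

\begin{corollary}
If $\bar\pi$ is the mirror image of $\pi$, then $\psi_n(\bar\pi)=\psi_n(\pi)$.
Moreover, the vectors $\psi_{2N}$ and $\psi_{2N+1}$ are proportional.
\end{corollary}

\section{Local relations}\label{local}

Operators act downwards, from input legs $i_1,i_2,\dots$ to output legs
$o_1,o_2,\dots$. A superscript $t$ denotes the reflection that exchanges inputs
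and outputs. Let $X_m$ be the sum of all configurations of a row of $m$
vertices of degree two, regarded as diagrams. Its horizontal edges are
$s_0,\dots,s_m$, and the two extreme ones are legs.

We call \emph{switch} a difference $[xv][yz]-[xy][zv]$. We use repeatedly the
following fact. \emph{A switch vanishes after gluing if one of the arcs $[xy]$,
$[zv]$ lies on a closed loop, or if both lie on the same line.} Indeed, the
reconnection does not then change which end points are joined.

\subsection{Local relations: bulk}

Consider the switch from one line to three lines
\[
\chi=[i\,o_1][o_2o_3]-[o_1o_2][i\,o_3].
\]
We define an operator $h$ on three consecutive legs by listing its non-zero
components. They are labelled by the occupations of the inputs and outputs.
\begin{equation}\label{defh}
\begin{gathered}
\begin{aligned}
101\to101&:\quad [i_1i_3][o_1o_3]-[i_1o_1][i_3o_3],\\
110\to011&:\quad [i_1o_2][i_2o_3]-[i_1i_2][o_2o_3],\\
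011\to110&:\quad [i_2o_1][i_3o_2]-[i_2i_3][o_1o_2],
\end{aligned}\\
001\to111:\ \chi,\qquad 100\to111:\ -\chi,\qquad 111\to111:\ \chi\chi^t,\\
111\to001:\ \chi^t,\qquad 111\to100:\ -\chi^t .
\end{gathered}
\end{equation}
This operator is invariant under both the horizontal and the vertical
reflection, and it preserves the alternating sum of the occupations.

Let $g$ be the part of $h$ formed by the components $101\to101$ and
$100\to111$, and let $\bar g$ be its mirror image. Put
\[
G=gX_2+X_2g^t .
\]
Here $g$ is glued on $(s_0,o_1,o_2)$, with $s_0$ regarded as an output, and
$g^t$ is glued on $(s_0,i_1,i_2)$, with $s_0$ regarded as an input. Write
$n_j=i_j+o_j$.

\begin{lemma}\label{lemG}
The operator $G$ vanishes unless $a=s_0$ and $b=s_2$ are occupied and
$n_1=n_2\ge1$. If $n_1=n_2=1$, with occupied legs $x$ and $y$ in the first and
second column, then
\[
G=\begin{cases}
[ay][xb]-[ax][yb]&\text{if $x,y$ are on opposite sides of the row},\\
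[ax][yb]-[ab][xy]&\text{if they are on the same side}.
\end{cases}
\]
If $n_1=n_2=2$, then
\[
G=[ai_1]\bigl([o_1i_2][o_2b]-[o_1o_2][i_2b]\bigr)
 +[ao_1]\bigl([i_1o_2][i_2b]-[i_1i_2][o_2b]\bigr).
\]
In particular $G$ equals its mirror image $\bar gX_2+X_2\bar g^t$.
\end{lemma}

\begin{proof}
A non-zero term requires $s_0=1$ and $s_2=1+n_1-n_2$, so there are $2+2n_1$
occupied ends. If $n_1=0$ there is only one diagram on these ends, and every
switch vanishes.

Let $n_1=1$, say $i_1=1$. The configuration of $X_2$ with these ends consists
of $[ai_1]$ and of a line through the second vertex. Let $\Delta$ be the other
planar pairing of the four ends minus this one. Then $gX_2=o_2\Delta$ and
$X_2g^t=-i_2\Delta$. Their sum is zero if $n_2=2$, and is the stated expression
if $n_2=1$.

If $n_1=2$, then $n_2=2$ and
$gX_2=[i_2b]([ao_1][i_1o_2]-[ai_1][o_1o_2])$. Adding the transposed term gives
the last formula. All these expressions are mirror symmetric.
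\end{proof}

We denote by $G_{j,j+1}$ a row in which the vertices $j$ and $j+1$ are replaced
by $G$. The conservation law is the following identity.

\begin{lemma}\label{bulk}
$hX_3+X_3h=G_{12}+G_{23}$.
\end{lemma}

\begin{proof}
Fix the occupations of the eight external legs, and put
\[
\sigma_1=2-s_0-n_1,\qquad \sigma_2=2-s_3-n_3 .
\]
Both sides vanish unless $n_2=2-\sigma_1-\sigma_2$. In a term of the left-hand
side, $h$ has an outer word, on the external legs, and an inner word, on the
row. The internal edges $(s_1,s_2)$ are then equal to $(\sigma_1,\sigma_2)$
plus a shift. The shift is zero if the two words agree, and otherwise it is
\[
\begin{array}{c|cccccc}
\text{outer}&111&111&001&100&110&011\\
\text{inner}&001&100&111&111&011&110\\ \hline
\text{shift}&(1,0)&(0,1)&(-1,0)&(0,-1)&(1,-1)&(-1,1)
\end{array}
\]
A term is present only if $s_1,s_2\in\{0,1\}$.

If $\sigma_1+\sigma_2=2$ there are two occupied ends, and both sides vanish. Up
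to mirror symmetry, four values of $(\sigma_1,\sigma_2)$ remain. In all of them
$G_{23}=0$, since $\sigma_1\ne1$.

\emph{Case $(-1,2)$.} Only the outer word $110$ can contribute. The edge $s_2$
then closes an arc of the switch into a loop, so the term is zero. Also
$G_{12}=0$.

\emph{Case $(0,0)$.} Only the outer word $111$ can contribute. For the inner
word $111$ the row consists of three separate lines. For the inner words $001$
and $100$ it joins, respectively, the first two and the last two of them. Call
these two operations $\cup_{12}$ and $\cup_{23}$. The three terms add up to
$\chi(\chi^t+\cup_{12}-\cup_{23})=0$. Again $G_{12}=0$.

\emph{Case $(0,1)$.} The row with these ends has one line through the first
vertex and one through the other two. Let $\Delta$ be the other planar pairing
minus this one. By symmetry assume $o_2=1$ and $i_2=0$.

The term $hX_3$ vanishes if $o_1=0$. If $o_1=1$ it equals $-\Delta$, which
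comes from the inner word $001$ when $o_3=1$, and from $011$ when $o_3=0$. The
component $\chi\chi^t$ contributes nothing, because $\chi^t$ annihilates an arc
on adjacent legs. The term $X_3h$ vanishes if $i_1=0$. If $i_1=1$ it equals
$\Delta$, which comes from the inner word $101$ when $i_3=1$, and from $111$
when $i_3=0$. The total is $(i_1-o_1)\Delta$. It vanishes if $s_0=0$, and in
all cases it equals $G_{12}$ by Lemma~\ref{lemG}.

\emph{Case $(-1,1)$.} Here $a=s_0$ is occupied, $n_1=n_2=2$, and exactly one
leg $b$ among $i_3,o_3,s_3$ is occupied. There is one term in $hX_3$, with
inner word $001$ if $b=o_3$ and $011$ otherwise. In either case it equals
$[ai_1]([o_1i_2][o_2b]-[o_1o_2][i_2b])$. Adding the transposed expression for
$X_3h$ gives $G_{12}$.
\end{proof}

\subsection{Local relations: left side}

We represent a diagonal vertex by an operator $K$ from its left edge to its
bottom edge. If both edges are occupied, $K$ joins them. If only one is
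occupied, $K$ attaches it to $R$. These three configurations have weight $1$,
and the empty one has weight $1/3$.

Row $k$ of the triangle is the operator $T_k=KX_{k-1}$, from $k-1$ legs to $k$
legs, and we put
\[
Z_k=T_k\cdots T_1 .
\]
The left edges of the rows are alternately occupied and empty. The first one
may be of either kind. The occupied left edges are the \emph{points} of $Z_k$.
When row $k$ carries a point, $g$ acts on this point and on the first two legs
below the row, and $g^t$ acts on it and on the first two legs above the row.

Suppose that rows $k$ and $k+2$ carry points $P$ and $P'$, and let $e$ be the
Temperley--Lieb generator acting on them. The first vertex of row $k+1$ has an
empty left edge. Write
\[
Z_{k+2}=Z^{\uparrow}+Z^{\downarrow}+Z^{0},
\]
according as the top edge, the bottom edge or the right edge of this vertex is
also empty.

\begin{lemma}\label{left}
We have $(e-I)Z^0=0$ and
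\begin{align*}
T_{k+2}T_{k+1}\,g\,Z_k&=(e-I)Z^{\uparrow}\qquad(k\ge2),\\
T_{k+2}\,g^t\,T_{k+1}Z_k&=(e-I)Z^{\downarrow}\qquad(k\ge1).
\end{align*}
\end{lemma}

\begin{proof}
In $Z^0$ the points $P$ and $P'$ are joined, which gives the first claim.

In $Z^\uparrow$ the line of $P'$ runs up to row $k+1$ and then along the edge
$s_1$ of that row. If the second leg below row $k$ is occupied, the line
continues along that leg. On these configurations the component $101\to101$ of
$g$ acts as $e-I$.

The component $100\to111$ applies when the first two legs below row $k$ are
empty, and it gives row $k+1$ two occupied inputs. If $s_1$ is occupied, the
arc of the switch joining these inputs lies on a loop, and the term vanishes.
If $s_1$ is empty, replace that arc by the edge $s_1$. This is a weight
preserving bijection onto the remaining configurations of $Z^\uparrow$, and the
switch again acts as $e-I$.

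The last identity follows from the same argument turned upside down. For $k=1$
the second vertex of row $2$ is diagonal. The replacement then exchanges its
two configurations of degree one, which have the same weight.
\end{proof}

\subsection{Local relations: diagonal}

Let $V=KX_1$ be the operator formed by the last two vertices of a row. Its
inputs are a left edge $\ell$ and a top edge $r$, and its outputs are $y,z$. We
indicate the occupations of $y,z$ by a subscript. The operator $V$ equals $V_0$
if no input is occupied, $V_1(s)$ if exactly one input $s$ is occupied, and
$[\ell r]V_2$ if both are, where
\begin{align*}
V_0&=[yz]_{11}+\one_{10},\\
V_1(s)&=\tfrac13[sy]_{10}+[sy]_{11}+[sz]_{01}+\one_{00},\\
V_2&=\tfrac13\one_{00}+\one_{01}.
\end{align*}
We write $V_1(R)$ when the incoming line is attached to $R$, and we put
\begin{gather*}
C(s)=([sy]-\one)_{10}+([sy]-\one)_{11},\qquad D=([yz]-\one)_{11},\\
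E(s)=V_1(s)-V_1(R).
\end{gather*}
Define a second operator $V'$, in the same way as $V$, from the vectors
\begin{equation}\label{Vprime}
V_0'=\tfrac32D,\qquad
V_1'(s)=\tfrac32E(s)-C(s)-\tfrac12D,\qquad
V_2'=-\tfrac12D .
\end{equation}
Explicitly,
\begin{equation}\label{V1prime}
V_1'(s)=-\tfrac12([sy]-\one)_{10}+\tfrac32([sz]-\one)_{01}
        +\tfrac12([sy]-[yz])_{11}.
\end{equation}

Let $B=KX_2$ be the operator formed by the last three vertices of a row. It
consists of a vertex with top edge $p$, bottom edge $x$ and right edge $\ell$,
followed by $V$. Let $B'$ be obtained from $B$ by replacing $V$ with $V'$.

\begin{lemma}\label{diag}
Let $h$ act on $(x,y,z)$, and glue to $(p,r)$ the outputs of the operator $V$
or $V'$ of the preceding row. Then
\[
(hB-KG)\,V=B'\,V-B\,V' .
\]
\end{lemma}

The proof is a finite computation, given in full in Appendix~\ref{app}. It is
here that the weight $1/3$ in $K$ is needed.

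\section{The ground state}\label{ground}

\subsection{Summing over the rows}

Let $h_j$ act on the legs $j-1,j,j+1$, and define on $k$ legs
\[
Q_k=\sum_{j=2}^{k-1}(-1)^{k-1-j}h_j .
\]
For $k\ge2$, let $Z_k'$ be obtained from $Z_k$ by replacing $V$ with $V'$ in
row $k$. Let $H_0$ be the sum of $e-I$ over all pairs of consecutive points of
$Z_k$, plus $\frac32(f_R-I)$ acting on the highest point.

\begin{proposition}\label{flux}
If $k\ge2$ and row $k$ carries a point, then
\begin{equation}\label{eqflux}
(-1)^{k+1}\bigl(Q_kZ_k-Z_k'\bigr)=(H_0+g)Z_k .
\end{equation}
\end{proposition}

\begin{proof}
Put $Y_k=Q_kZ_k-Z_k'$. Let $k\ge3$ and $m=k-1$. The alternating sum of
Lemma~\ref{bulk} along the row gives
\[
Q_mX_m+X_mQ_m=G_{m-1,m}+(-1)^kG_{12}.
\]
For $m=2$ both sides are zero. Since $Q_k=h_m-Q_m$, we get
\[
Q_kT_k-T_kQ_{k-1}=\bigl(h_mT_k-KG_{m-1,m}\bigr)+(-1)^{k+1}KG_{12}.
\]
Apply this to $Z_{k-1}$. By Lemma~\ref{diag} the bracket gives
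$Z_k'-T_kZ_{k-1}'$. Hence
\begin{equation}\label{rec}
Y_k=T_kY_{k-1}+(-1)^{k+1}(gT_k+T_kg^t)Z_{k-1},
\end{equation}
where the last term is absent if row $k$ carries no point.

Suppose that \eqref{eqflux} holds for $k$. Two applications of \eqref{rec} give
\[
(-1)^{k+1}Y_{k+2}
=T_{k+2}T_{k+1}(H_0+g)Z_k+T_{k+2}\,g^t\,T_{k+1}Z_k+gZ_{k+2}.
\]
By Lemma~\ref{left} this is \eqref{eqflux} for $k+2$. It remains to treat $k=2$
and $k=3$. Let $P$ be the highest point.

If $P$ is on row $2$, then $Z_2=\frac13V_1(P)+V_2$. From the definitions,
\begin{gather*}
Z_2'=\tfrac12E(P)-\tfrac13C(P)-\tfrac23D,\qquad
gZ_2=E(P)-\tfrac13C(P)-\tfrac23D,\\
(f_R-I)Z_2=-\tfrac13E(P).
\end{gather*}
Since $Q_2=0$, this proves \eqref{eqflux} for $k=2$.

If $P$ is on row $1$, then $Z_2=V_1(P)+V_0$ and $(f_R-I)Z_2=-E(P)$. Thus
\[
Y_2=-Z_2'=\tfrac32(f_R-I)Z_2+C(P)-D .
\]
In the notation of Lemma~\ref{left} with $k=1$, we have $Z^\uparrow=T_3V_0$. In
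these configurations $P$ is attached to $R$ and $P'$ is joined to the leg $y$
of $V_0$. Therefore
\[
(e-I)Z^\uparrow
=T_3\bigl(([Py]-[yz])_{11}+([Py]-\one)_{10}\bigr)=T_3\bigl(C(P)-D\bigr).
\]
Now \eqref{rec} and Lemma~\ref{left} give \eqref{eqflux} for $k=3$.
\end{proof}

\subsection{The bottom side}

Define a covector $W_m$ on $m$ legs as a sum over the tilings of the legs by
two kinds of tiles. A \emph{monomer} is an occupied leg attached to $L$, and
has weight $1$. A \emph{dimer} is a pair of adjacent empty legs, and has weight
$2/3$. We put $W_0=1$ and $W_{-1}=0$. Write $\langle L|$ for the monomer and
$\langle0|$ for the covector of an empty leg, and set
\[
\Omega_m=W_m+W_{m-1}\otimes\langle0| .
\]

This covector describes the last row of the triangle. Each off-diagonal vertex
of row $n$ has its bottom edge occupied. Its second edge goes up, to a
neighbouring off-diagonal vertex, or to the vertex $(n,n)$. These possibilities
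give a monomer, a dimer, and the factor $\langle0|$ in $\Omega_{n-1}$. The
number of dimers is $\lfloor\nu/2\rfloor$.

The grid is bipartite and all the diagonal vertices lie in the same class.
Counting the occupied edges from each of the two classes shows that the total
degree of the diagonal vertices depends only on $n$. If $\lambda$ of them have
degree zero, this total is $2n-2\lambda-\mu$. Hence the weight $3^{-\lambda}$
supplied by the operators $K$ is proportional to $3^{\lfloor\mu/2\rfloor}$.
Consequently
\begin{equation}\label{psi}
\sum_\pi\psi_n(\pi)\,\pi=c_n\,\Omega_{n-1}Z_{n-1},\qquad c_n>0,
\end{equation}
where row $n-1$ carries point $1$.

\begin{lemma}\label{bottom}
If $m\ge2$ and row $m$ carries a point, then
\[
\Omega_mQ_mZ_m=\Omega_mZ_m',\qquad
\Omega_m\,g\,Z_m=\tfrac32(f_L-I)\,\Omega_mZ_m .
\]
\end{lemma}

\begin{proof}
We first show that $W_mQ_m=0$, by going through the output words of $h$.
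\begin{itemize}
\item The word $101$ occurs in no tiling.
\item The word $111$ gives zero, since $\langle LLL|\chi=0$.
\item The word $001$ is a dimer followed by a monomer, and the word $100$ is
the same two tiles in the opposite order. They give $\chi^t$ and $-\chi^t$, and
cancel.
\item The word $011$ occurs when a dimer is followed by two monomers, and the
word $110$ when two monomers are followed by a dimer. On the four legs involved
both give $\langle0|\otimes(\langle LL|-\cup)\otimes\langle0|$, where $\cup$
joins two legs. The centres of $h$ in the two terms are adjacent, so the terms
have opposite signs in $Q_m$ and cancel.
\end{itemize}
Since $Q_m=h_{m-1}-Q_{m-1}$, it follows that
$\Omega_mQ_m=(W_{m-1}\otimes\langle0|)\,h_{m-1}$ for $m\ge3$. Only the output
word $110$ contributes here. So for all $m\ge2$,
\[
\Omega_mQ_m=W_{m-3}\otimes\langle0|\otimes(\langle LL|-\cup).
\]
The covector $\langle LL|-\cup$ annihilates $V_0$ and $V_2$. On $V_1(s)$ it
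gives the difference $\Lambda$ between attaching $s$ to $L$ and attaching it to
$R$. On the other hand,
\[
\Omega_m=W_{m-2}\otimes\bigl(\langle LL|+\langle L0|+\tfrac23\langle00|\bigr)
+\tfrac23\,W_{m-3}\otimes\langle0|\otimes\bigl(\langle0L|+\langle00|\bigr).
\]
Both brackets annihilate $D$, and hence $V_0'$ and $V_2'$. By \eqref{V1prime},
their values on $V_1'(s)$ are $\frac12\Lambda-\frac12\Lambda=0$ and
$\frac32\Lambda$. Thus $\Omega_mQ_mV=\Omega_mV'$, which proves the first
identity.

For the second, note that $\Omega_m$ vanishes on words beginning with $01$. It
equals $\langle LL|\otimes\Omega_{m-2}$ on words beginning with $11$, and
$\frac23\langle00|\otimes\Omega_{m-2}$ on words beginning with $00$. So only
the component $-\chi$ of $g$ contributes, and attaching its last two outputs to
$L$ turns it into $f_L-I$. We obtain $\frac32(f_L-I)$ applied to the part of
$\Omega_mZ_m$ in which the first leg is empty. In the remaining part point $1$
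is attached to $L$ through that leg, so $f_L-I$ annihilates it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For $n=2$ we have $\Omega_1Z_1=c+o$, which lies in the kernel of $H$. For
$n\ge3$, apply $\Omega_{n-1}$ to \eqref{eqflux} with $k=n-1$. By
Lemma~\ref{bottom} the left-hand side vanishes, and the right-hand side is
\[
\bigl(H_0+\tfrac32(f_L-I)\bigr)\Omega_{n-1}Z_{n-1}=H\,\Omega_{n-1}Z_{n-1}.
\]
Hence the non-zero vector \eqref{psi} lies in the kernel of $H$, and
Proposition~\ref{kernel} concludes the proof.
\end{proof}

\subsection{The quotient with identified boundaries}

Proposition~\ref{flux} also applies to diagonally symmetric ASMs, whose
enumeration is studied in \cite{BFK}. Given a symmetric ASM $(a_{ij})$ of order
$N$, use the rules of Section~\ref{asm} on the triangle with $N$ rows, taking
$n=N+1$ in the parity conditions. Row $N$ then carries a point, and the bottom
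edges read $0101\cdots$.

There are $N$ occupied external edges in all. Number them along the boundary,
from the bottom right corner to the top. They define a link pattern with a
single boundary, the diagonal. As before, $\mu$ is the number of non-zero
diagonal entries.

\begin{theorem}\label{ds}
Choose a symmetric ASM of order $N$ with probability proportional to
$3^{\mu/2}$. Its link pattern has the law obtained from $\mathbb P_N$ by
identifying $L$ with $R$.
\end{theorem}

\begin{proof}
The case $N=1$ is trivial. For $N\ge2$, take the component of \eqref{eqflux}
with $k=N$ and output word $0101\cdots$. On this component $(-1)^{N+1}Q_N$ is
minus the sum of $e-I$ over consecutive bottom points, and $g$ is $e-I$ for the
two points next to the corner.

The word ends with $01$ for even $N$ and with $10$ for odd $N$. Comparing these
components of $V$ and $V'$ gives $(-1)^NZ_N'=-\frac32(f-I)Z_N$, where $f$ acts
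like $f_R$ on the last bottom point. So \eqref{eqflux} states that this
component of $Z_N$ is annihilated by \eqref{ham} with $L=R$. The weights in
$Z_N$ are proportional to $3^{\mu/2}$ by the degree count above. The stationary
vector is unique, as in Proposition~\ref{kernel}, and identifying the labels
commutes with the generators.
\end{proof}

\section{Conclusions and perspectives}

We have shown that each component of the ground state of the fully open strip
is a weighted count of totally symmetric alternating sign matrices. This gives
a Razumov--Stroganov correspondence to a boundary condition and to a symmetry
class that, to our knowledge, had none. The argument requires neither the sum
rule nor the polynomial solution of the qKZ equations.

Several questions remain. The relations on the diagonal and at its intersection
with the bottom side are tied to the value $3/2$ of the couplings. We do not
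know a positive model for general $\alpha_L,\alpha_R$, not even for the value
$\alpha_L=\alpha_R=1$ considered in \cite{MNGB}. The sum rule of
\cite{Can,dGPS} suggests that the total weight of the TSASMs factorizes, which
we have not proved. Finally, the symmetry $\psi_n(\bar\pi)=\psi_n(\pi)$
exchanges a median of the matrix with a diagonal, and it would be good to
explain it by a direct construction.

\appendix

\section{The relation on the diagonal}\label{app}

We prove Lemma~\ref{diag}. By Lemma~\ref{lemG} we have $KG=K\bar gX_2+J$, where
$J=KX_2\bar g^t$. Let $b$ be the left edge of the diagonal vertex.

\medskip\noindent\emph{Step 1.} We claim that $hB-K\bar gX_2=B^+$, where $B^+$
is obtained from $B$ by replacing $V$ with the operator
\[
V^+=\begin{cases}
([\ell z]-[\ell r])_{01}+\frac13([\ell y][rz]-[\ell r][yz])_{11}
 &\text{if }(\ell,r)=(1,1),\\
([\ell y]-[yz])_{11}&\text{if }(\ell,r)=(1,0),\\
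0&\text{if }\ell=0.
\end{cases}
\]

First consider the terms of $hB$ in which $K$ joins $b$ to $z$. If $y$ is
empty, they cancel the corresponding terms of $K\bar gX_2$. If $y$ is occupied,
then $h$ acts on an arc $[yz]$ and gives zero.

Next consider the terms whose last output is empty. In $hB$ they come from
$111\to100$ and $011\to110$, with the third input attached to $R$. In
$K\bar gX_2$ they come from $101\to101$ and $001\to111$, with the third output
attached to $R$. By \eqref{defh} these are the same switches, and they cancel.

The remaining terms all belong to $hB$. The components $111\to001$ and
$110\to011$ give zero if $\ell$ is occupied. If $\ell$ is empty, replace the
arc joining their first two inputs by the edge $\ell$. This gives the part of
$B^+$ with $x$ empty. The components $101\to101$ and $100\to111$, with $\ell$
occupied, give the part of $B^+$ with $x$ occupied.

Three terms are left: $100\to111$ with $\ell$ empty, $001\to111$ with $b$
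empty, and $111\to111$ with $\ell$ and $b$ empty. In each of them $r$ is
occupied and a single line $v$ enters the first vertex. Writing the line on
which $\chi$ acts as its argument, they equal
\[
-\chi(v),\qquad [vr]\,\chi(R),\qquad \chi(v)-[vr]\,\chi(R).
\]
Their sum is zero, which proves the claim.

\medskip\noindent\emph{Step 2.} It remains to prove that
\begin{equation}\label{nine}
(B'-B^++J)\,V_d=B\,V_d',\qquad d=0,1,2,
\end{equation}
where the outputs of $V_d$ and $V_d'$ are now called $p,r$.

Let $U\in\{0,1,2\}$ be the number of empty edges among the left and bottom
edges of the first vertex of $B$. That vertex acts as follows.
\begin{itemize}
\item If $U=0$, then $p$ and $\ell$ are empty. We omit the arc formed by the
other two edges.
\item If $U=1$, the occupied one of the two edges, which we call $u$, is joined
to $p$ if $p$ is occupied, and to $\ell$ otherwise.
\item If $U=2$, then $p$ is joined to $\ell$.
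\end{itemize}
The non-zero components of $J$, read from \eqref{defh}, are
\[
\begin{array}{lll}
(p,r)=(1,0),&U=1:&([uy][pz]-[pu][yz])_{11}+([uy]-[pu])_{10},\\
(p,r)=(1,1),&U=1:&([pu][rz]-[pr][uz])_{01}+([pu]-[pr])_{00},\\
(p,r)=(1,1),&U=0:&([py][rz]-[pr][yz])_{11}+([py]-[pr])_{10}.
\end{array}
\]
Eight of the nine cases of \eqref{nine} are listed below. The argument of $C$
and $E$ is the only incoming line: it is $s$ if $d=1$, and $u$ if $U=1$. We use
$V_1'(R)=-\frac12D$.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c|c|c}
(d,U)&B'V_d&B^+V_d&JV_d&BV_d'\\ \hline
(0,0),\,(2,0),\,(2,2)&0&0&0&0\\
(0,2)&-D&-D&0&0\\
(0,1),\,(1,0)&\frac32E-C+D&0&C-D&\frac32E\\
(2,1),\,(1,2)&\frac12E-\frac13C-\frac23D&E-\frac13C-\frac23D&0&-\frac12E
\end{array}
\]
Each row satisfies \eqref{nine}. In the last case, $(d,U)=(1,1)$, we have
\begin{align*}
B'V_1(s)&=V_1'(u)-\tfrac12[su]D,\\
B^+V_1(s)&=([uz]-[su])_{01}+\tfrac13([uy][sz]-[su][yz])_{11}+([uy]-[yz])_{11},\\
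JV_1(s)&=\tfrac13([uy][sz]-[su][yz])_{11}+\tfrac13([uy]-[su])_{10}\\
&\qquad+([su]-[uz])_{01}+([su]-\one)_{00},\\
BV_1'(s)&=([su]-\one)\bigl(\tfrac32V_2-\tfrac12V_0\bigr)
+\tfrac12\bigl([su]V_1(R)-V_1(u)\bigr).
\end{align*}
Both sides of \eqref{nine} are then equal to
\begin{multline*}
([su]-\one)_{00}
+\bigl(\tfrac12\one-\tfrac13[su]-\tfrac16[uy]\bigr)_{10}
+\bigl(2[su]-\tfrac12[uz]-\tfrac32\one\bigr)_{01}\\
+\tfrac12\bigl([su]+[yz]-[uy]-[su][yz]\bigr)_{11}.
\end{multline*}
This completes the proof of Lemma~\ref{diag}.\qed

\end{document}
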